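\documentclass[a4paper,reqno]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{mainthm}{Main Theorem}
\numberwithin{equation}{section}

\newcommand{\g}{\mathfrak{g}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\sll}{\mathfrak{sl}}
\newcommand{\cent}{\mathfrak{z}}
\newcommand{\kk}{\kappa}
\newcommand{\pd}{\partial}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\HC}{\mathrm{HC}}
\newcommand{\Hilb}{\mathrm{Hilb}}
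\DeclareMathOperator{\str}{str}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\Ber}{Ber}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\sgn}{sgn}

\title{Center of affine $\gl_{m|n}$ at the critical level in arbitrary characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the center of the affine vertex superalgebra $V^{\kk_c}(\gl_{m|n})$ at the critical level, for all $m,n$ and in every characteristic $p\geq0$. It is generated by the $p$-center together with the coefficients of the Molev--Ragoucy Berezinian and their divided derivatives. Over $\Z$ the Berezinian alone suffices. We also determine the center of the completed enveloping algebra.

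The Harish-Chandra centers for $\gl_{m|n}$ and $\sll_{m|n}$ are identified with rings of gauge invariants, which generalize the large level limit of the parafermion vertex algebra. The main tool is local cohomology on the Hilbert scheme of points in the plane.
\end{abstract}

\maketitle

\section{Introduction}

Let $V^{\kk_c}(\g)$ be the universal affine vertex superalgebra of a Lie superalgebra $\g$ at the critical level $\kk_c$, and let $\cent(V^{\kk_c}(\g))$ be its center. For a complex simple Lie algebra, B.~Feigin and E.~Frenkel \cite{FF} described this center, and that of the completed enveloping algebra, in terms of opers; see \cite{F}. In characteristic $p>0$ there are two natural central subalgebras: the \emph{$p$-center} $\cent_p$ of \cite{AW} and the \emph{Harish-Chandra center} $\cent_{\HC}$, formed by the invariants of the arc group. T.~Arakawa, L.~Topley and J.~Villarreal \cite{ATV} proved, under lower bounds on $p$, that together they generate the center. G.~Dhillon and I.~Losev \cite{DL} described $\cent_{\HC}$ at non-critical levels.

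Less is known for Lie superalgebras. A.~Molev and E.~Ragoucy \cite{MR} constructed central elements $S_1,S_2,\dots$ for $\gl_{m|n}$ as coefficients of a Berezinian, and these were conjectured to generate the center as a differential algebra. The case $\gl_{1|1}$ was settled in \cite{MM}; see also \cite{A}. D.~Adamovi\'c and S.~Nakatsuka \cite{AN} settled $\gl_{2|1}$ by proving
\begin{equation}\label{AN}
\cent(V^{\kk_c}(\gl_{2|1}))\simeq\cent(\W^{\kk_c}(\gl_{2|1}))\simeq K^\infty(\gl_2),
\end{equation}
and likewise for $\sll_{2|1}$. Here $K^\infty$ is the large level limit of the parafermion vertex algebra. They conjectured that for $m>n$ it should be replaced by the limit of a coset of a hook-type $\W$-algebra. With B.~Feigin they then determined the center for $\gl_{m|1}$ \cite{AFN}. All these results are over $\C$.

In this paper we treat all $\gl_{m|n}$ in all characteristics, including $p=2$. We may assume $m\geq n\geq1$. On the dual side, consider a monic differential operator $W$ of order $m-n$, a connection $\pd+a$ of rank $n$, a vector $b$ and a covector $c$ on the formal disc. Let $\K_{m|n}$ be the ring of gauge invariant polynomial functions of $(W,a,b,c)$. Write $JG$ for the arc group of $GL_m\times GL_n$ and $\pd^{(r)}$ for the divided powers of the translation operator.

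\begin{mainthm}[Theorems \ref{center}, \ref{duality}/Corollaries \ref{integral}, \ref{sl}]
Let $\g=\gl_{m|n}$ over an algebraically closed field of characteristic $p\geq0$.
\begin{enumerate}
\item The center of $V^{\kk_c}(\g)$ is generated by $\cent_p$ and the elements $\pd^{(r)}S_l$, and
\[\cent(V^{\kk_c}(\g))\simeq\cent_p\otimes_{\cent_p^{JG}}\cent_{\HC}.\]
\item There is an isomorphism of commutative vertex algebras $\cent_{\HC}\simeq\K_{m|n}$. It identifies the Harish-Chandra center for $\sll_{m|n}$ with the invariants of the shifts $\pd\mapsto\pd+\mu(t)$.
\item The center of the completed enveloping algebra is topologically generated by its $p$-center and the Fourier coefficients of the fields $Y(S_l,w)$.
\item Over $\Z$, the center of $V^{\kk_c}(\g)$ is generated as a ring by the $\pd^{(r)}S_l$.
\end{enumerate}
\end{mainthm}

For $p=0$ we have $\cent_{\HC}=\cent$ and $\K_{2|1}=K^\infty(\gl_2)$, and (1) is the Molev--Ragoucy conjecture. For $p>0$ a new feature appears. Unlike the case of Lie algebras, $\cent_{\HC}$ is strictly larger than the reduction of the integral center. The additional generators correspond to the $p$-curvature of $\pd+a$. The character of $\cent_{\HC}$ is given by \eqref{character}.

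Let us outline the proof. The symbol of a central element is determined by its restriction to the even part of $\g$, and this restriction satisfies a first order differential condition (\S\ref{sec:classical}). The main step is to solve that condition (\S\ref{sec:susy}). We embed the functions in question into a local cohomology group on a relative Hilbert scheme of a family of plane curves. There the condition becomes the vanishing of a relative de Rham differential, which is easy to analyze in any characteristic. All solutions lift to central elements (\S\ref{sec:center}), and the same condition controls the gauge invariants (\S\ref{sec:dual}).

The first isomorphism in \eqref{AN} also holds in every characteristic, with $\cent_{\HC}$ on the left (Corollary \ref{W}). We do not prove its analogue for $\W$-superalgebras of higher rank.

\section{Affine vertex superalgebras}

Throughout, $\Bbbk$ is an algebraically closed field of characteristic $p\geq0$. For a commutative $\Bbbk$-algebra $R$, we write $R^p$ for the subalgebra of $p$-th powers if $p>0$, and put $R^p=\Bbbk$ if $p=0$. For $p=0$ the $p$-center is $\Bbbk$, and all generators and character factors involving $p$ are to be omitted.

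Let $\g=\gl_{m|n}$ and $\s=\sll_{m|n}$, with matrix units $e_{ij}$. Put $\bar\imath=0$ for $i\leq m$ and $\bar\imath=1$ otherwise. At the critical level the modes $x[r]=xt^r$ satisfy
\[
[x[r],y[s]]=[x,y][r+s]+r\delta_{r+s,0}\,\kk_c(x,y),\qquad
\kk_c(x,y)=(n-m)\str(xy)+\str x\,\str y .
\]
In the complex enveloping algebra, the $e_{ij}[r]$ generate a ring $U_\Z$ with a PBW basis. Set
\[
U=U_\Z\otimes\Bbbk,\qquad U_\nu=U/U\,t^\nu\g[t]\quad(\nu\geq0),\qquad \widetilde U=\varprojlim U_\nu .
\]
The completed enveloping algebra is $\widetilde U$, and its center is understood in the super sense. The Lie superalgebra $\g[t]$ acts on each $U_\nu$ by the adjoint action.

The vertex superalgebra is $V=V^{\kk_c}(\g)=U_0\simeq U(t^{-1}\g[t^{-1}])$, with integral form $V_\Z$. It is graded by weight, $x[-r]$ having weight $r$. Its center is $\cent=V^{\g[t]}$, and the product in $\cent$ agrees with that of $U(t^{-1}\g[t^{-1}])$. The group $JG=(GL_m\times GL_n)(\Bbbk[[t]])$ acts on $V$ through
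\[
g\cdot x=gxg^{-1}+\Res\kk_c(g^{-1}g',x),\qquad x\in\g((t)),
\]
and this action is defined over $\Z$. We put $\cent_{\HC}=\cent\cap V^{JG}$.

\subsection{The $p$-center}
Let $p>0$. For even $x\in\g$ one has $(\ad x[r])^p=\ad(x^p[pr])$, so
\[
\xi(x[r])=x[r]^p-(x^p)[pr]
\]
is central in $U$. These elements generate the $p$-center of $U$. Those with $r<0$ generate the $p$-center $\cent_p\subset\cent$. Let $\Xi_+(t)$ and $\Xi_-(t)$ be the matrices of sizes $m$ and $n$ with entries $(-1)^{\bar\imath}\sum_{r\geq0}\xi(e_{ij}[-1-r])t^{pr}$, where $i,j\leq m$ and $i,j>m$ respectively.

\begin{lemma}\label{pcenter}
The subalgebra $\cent_p$ is $JG$-stable, and the coefficients of $\det(z+\Xi_\pm(t))$ lie in $\cent_{\HC}$.
\end{lemma}
\begin{proof}
Extend $\xi$ termwise to $\g_{\bar0}((t))$. It is $p$-semilinear by Jacobson's formula. It suffices to prove $g\cdot\xi(x)=\xi(gxg^{-1})$, since $JG$ then acts on $\Xi_\pm$ by conjugation.

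Conjugates of diagonal matrices span $\g_{\bar0}$. Hence, modulo any power of $t$, the group $JG$ is generated by constant matrices and by diagonal matrices with entries of the form $1-ct^s$. The identity is clear for constant $g$. It is also clear for diagonal $g$ and $x=e_{ij}[r]$ with $i\neq j$, because the modes of $e_{ij}$ commute.

Finally, a diagonal $g$ adds to $e_{ii}[r]$ a scalar $\gamma_r$, which is a fixed integer combination of the residues $\Res t^rg_j'/g_j$. The expansion $(1-ct^s)'/(1-ct^s)=-s\sum_{k\geq1}c^kt^{sk-1}$ gives $\gamma_r^p=\gamma_{pr}$. So $\xi(e_{ii}[r])$ is fixed.
\end{proof}

\subsection{Segal--Sugawara vectors}
Let $T=(T_{ij})$ be the matrix with entries $T_{ij}=\delta_{ij}+\epsilon(\delta_{ij}\pd+(-1)^{\bar\imath}e_{ij}[-1])$, where $\epsilon$ is a formal variable. Write $T^{-1}=(T'_{ij})$ and
\[
\Ber T=\sum_{\sigma\in\mathfrak S_m}\sgn\sigma\;T_{\sigma(1)1}\cdots T_{\sigma(m)m}
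\sum_{\tau\in\mathfrak S_n}\sgn\tau\;T'_{m+1,m+\tau(1)}\cdots T'_{m+n,m+\tau(n)} .
\]
Move all powers of $\pd$ to the right, and let $S_l$ be the coefficient of $\epsilon^l\pd^0$.

\begin{theorem}[{\cite[\S\S2--3]{MR}}]\label{MR}
Over $\C$, the $S_l$ lie in $\cent$ and the Fourier coefficients of $Y(S_l,w)$ are central in $\widetilde U$. Moreover,
\[
\Ber T=d_1\cdots d_m\,d_{m+1}^{-1}\cdots d_{m+n}^{-1},\qquad
d_i=T_{ii}-\sum_{j,k<i}T_{ij}\big((T^{(i-1)})^{-1}\big)_{jk}T_{ki},
\]
where $T^{(i-1)}$ is the upper left submatrix of size $i-1$.
\end{theorem}

The definition shows that $S_l\in V_\Z$. The Fourier coefficients of $Y(S_l,w)$ are integral too, being computed by normally ordered products of divided derivatives. Centrality and $JG$-invariance are identities in torsion-free $\Z$-modules, so they can be checked over $\C$. Therefore Theorem \ref{MR} holds over $\Bbbk$, and $\pd^{(r)}S_l\in\cent_{\HC}$.

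\section{Affine supersymmetric polynomials}\label{sec:susy}

\subsection{Generators and character}
Consider the generic monic polynomials
\[
P=z^m+\sum_{i<m,\ r\geq0}P_{i,r}z^it^r,\qquad Q=z^n+\sum_{i<n,\ r\geq0}Q_{i,r}z^it^r .
\]
Put $R=\Bbbk[P_{i,r},Q_{i,r}]$ and $B=\Bbbk[Q_{i,r}]$. Give $P_{i,r}$ weight $m-i+r$ and $Q_{i,r}$ weight $n-i+r$. Let $A\subset R$ be generated by the coefficients of $P/Q\in R[[t]]((z^{-1}))$. We define the algebra of affine supersymmetric polynomials by
\[
\Lambda=\{f\in R\mid df\in R\,dA\}=\ker\big(d\colon R\to\Omega_{R/A}\big).
\]
Write $\theta=Q\,dP-P\,dQ=\sum_{i<m+n,\,r\geq0}\theta_{i,r}z^it^r$. Since $\theta=Q^2d(P/Q)$, the $\theta_{i,r}$ generate $R\,dA$. Let $\rho$ be the resultant of $P(z,0)$ and $Q(z,0)$. The Sylvester matrix of $P,Q$ is invertible over $R[\rho^{-1}][[t]]$, so the $\theta_{i,r}$ form a basis of $\Omega_R[\rho^{-1}]$. Thus
\begin{equation}\label{criterion}
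df=\sum f^{i,r}\theta_{i,r}\ \text{ with }f^{i,r}\in R[\rho^{-1}],\qquad\text{and}\qquad f\in\Lambda\iff\text{all }f^{i,r}\in R .
\end{equation}
For a partition $\lambda$, let $\mathsf h(x)$ denote its hook lengths and $\mathsf n(\lambda)=\sum(i-1)\lambda_i$.

\begin{theorem}\label{susy}
We have $\Lambda=A\cdot B^p$ and
\begin{equation}\label{character}
\ch\Lambda=\prod_{l=1}^{m-n}\frac1{(q^l;q)_\infty}\sum_{\ell(\lambda)\leq n}
\frac{q^{(m-n+1)|\lambda|+2\mathsf n(\lambda)}}{\prod_{x\in\lambda}(1-q^{\mathsf h(x)})^2}
\prod_{i=1}^n\frac1{(q^{p(n-i+1+\lambda_i)};q^p)_\infty}.
\end{equation}
The character of $A$ is obtained by omitting the last product. In particular, it does not depend on $p$.
\end{theorem}

Generators of the ordinary supersymmetric polynomials in characteristic $p$ were found in \cite{GMZ}. The rest of this section proves Theorem \ref{susy}.

Divide $P=WQ+N$ with $\deg_zN<n$. The coefficients of $W$ split off as a polynomial tensor factor of $R$, $A$ and $\Lambda$, and the remaining factors depend only on $N/Q$. So we may assume $m=n$. To return to $m>n$, one raises the weights of the coefficients of $N$ by $m-n$.

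Write $N/Q=\sum_{k,r\geq0}h_{k,r}z^{-k-1}t^r$. Give $z$ weight $1$ and $t$ weight $-1$, and put
\[
H=\Bbbk[t^{\pm1},z]/\Bbbk[t,z],\qquad F=\Sym H .
\]
The map $F\to R$, $z^kt^{-r-1}\mapsto h_{k,r}$, preserves weights and has image $A$. The ring $R$ is freely generated over $B$ by the $h_{k,r}$ with $k<n$. The other $h_{k,r}$ are determined by the fact that $Q\cdot(N/Q)$ has no negative powers of $z$. This says that
\[
R=(B\otimes F)/J=\Sym_B\big((B\otimes H)/Q(B\otimes H)\big),
\]
where $J$ is the ideal generated by $QH$. Let $d_B$ be the $F$-linear differential of $B\otimes F$. A lift $\tilde f\in B\otimes F$ of $f\in R$ then satisfies
\begin{equation}\label{lift}
f\in\Lambda\iff d_B\tilde f\in J\,\Omega_B+B\,d_BJ .
\end{equation}

All these objects are graded by the degree $d$ in $H$. Fix $d\geq1$, the case $d=0$ being clear. To prove the theorem in a given weight, we choose $M\geq d$ larger than that weight and set $Q_{i,r}=0$ for $r\geq M$. This changes nothing in that weight, and now $Q\in B[t,z]$.

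\subsection{Hilbert scheme}
Let $\Hilb$ be the Hilbert scheme of ideals $I\subset\Bbbk[t,z]$ of colength $d$, and let $L$ be the line bundle with fibers $\bigwedge^d(\Bbbk[t,z]/I)$. Identify a partition $\lambda$ of $d$ with the set of monomials $z^it^r$ with $r<\lambda_{i+1}$. Let $I_\lambda$ be the ideal spanned by the other monomials.

We use the following standard facts, valid in any characteristic \cite{ES,H}. The variety $\Hilb$ is smooth of dimension $2d$. The locus $\cU_\lambda$ where $\lambda$ is a basis of $\Bbbk[t,z]/I$ is open and affine. The weight grading defines a $\mathbb G_m$-action whose fixed points are the $I_\lambda$, with cotangent weights $\pm\mathsf h(x)$, $x\in\lambda$.

Let $Z\subset\Hilb$ be the locus where $t$ acts nilpotently. Since the Hilbert--Chow morphism is proper, $Z$ is the attracting set of the action. The limit of $I\in Z$ contains the top weight components of the elements of $I$. By \cite{BB}, $Z$ is the disjoint union of the attracting cells $Z_\lambda\simeq\mathbb A^d$, and $Z_\lambda$ is closed in $\cU_\lambda$. If $\cU_\mu$ meets $Z_\lambda$ with $\mu\ne\lambda$, the ratio of the two Pl\"ucker coordinates is a nonzero function on $Z_\lambda$ vanishing at $I_\lambda$, so it has positive weight. Hence the cells can be ordered so that each initial union is closed.

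Put $\cU=\bigcup_{\ell(\lambda)\leq n}\cU_\lambda$. If $I\in Z$ contains a polynomial that is monic of degree $n$ in $z$, then its limit contains $z^n$, so $I\in\cU$. It follows that $Z\cap\cU=\bigsqcup_{\ell(\lambda)\leq n}Z_\lambda$. For a quasi-coherent sheaf $\mathcal E$ on $\cU$, set
\[
\bH(\mathcal E)=H^d_{Z\cap\cU}(\cU,L\otimes\mathcal E).
\]
We compute this cell by cell, as in Kempf's treatment of the Cousin complex \cite{K}. Locally free sheaves may have infinite rank.

\begin{lemma}\label{cells}
\textup{(1)} The functor $\bH$ is right exact, and it is exact on short exact sequences of locally free sheaves. The restriction $H^d_Z(\Hilb,L)\to\bH(\cO_\cU)$ is surjective.

\textup{(2)} If $\mathcal E$ is equivariant and locally free, with fibers $\mathcal E_\lambda$ at $I_\lambda$, then
\[
\ch\bH(\mathcal E)=\sum_{|\lambda|=d,\ \ell(\lambda)\leq n}\frac{q^{d+2\mathsf n(\lambda)}}{\prod_{x\in\lambda}(1-q^{\mathsf h(x)})^2}\,\ch\mathcal E_\lambda .
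\]
\end{lemma}
\begin{proof}
The cell $Z_\lambda$ is smooth of codimension $d$ in the smooth affine variety $\cU_\lambda$. So $H^i_{Z_\lambda}$ vanishes for $i>d$ on all quasi-coherent sheaves, and for $i<d$ on locally free ones. By the excision sequences, the same holds for every locally closed union of cells. This gives (1); for the last claim use $H^{d+1}_{Z\setminus\cU}(\Hilb,L)=0$.

It also shows that $\bH(\mathcal E)$ is filtered with quotients $H^d_{Z_\lambda}(L\otimes\mathcal E)$. The coordinates along $Z_\lambda$ have weights $\mathsf h(x)$, and the normal coordinates have weights $-\mathsf h(x)$. Hence such a quotient has character
\[
\ch L_\lambda\cdot\ch\mathcal E_\lambda\cdot\prod_{x\in\lambda}\frac{q^{\mathsf h(x)}}{(1-q^{\mathsf h(x)})^2}.
\]
The weight of $L_\lambda$ is $\mathsf n(\lambda)-\mathsf n(\lambda')$, and $\sum\mathsf h(x)=\mathsf n(\lambda)+\mathsf n(\lambda')+d$. This gives (2).
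\end{proof}

Let $\Sigma_d=\Bbbk[t_1,\dots,t_d]^{\mathfrak S_d}$, and write $H^d_0$ for local cohomology of $\Sigma_d$-modules at the origin. The characteristic polynomial of $t$ defines a map $\Hilb\to\Spec\Sigma_d$ whose zero fiber is $Z$ as a set. The wedge product $\Bbbk[t,z]^{\otimes d}\to\Gamma(\Hilb,L)$ is alternating and $\Sigma_d$-linear. It induces
\[
H^{\otimes d}=H^d_0(\Bbbk[t,z]^{\otimes d})\longrightarrow H^d_0(\Gamma(\Hilb,L))\longrightarrow H^d_Z(\Hilb,L).
\]
The equality comes from the \v Cech complex of $t_1,\dots,t_d$, on which a transposition acts with an extra sign. So the composite is symmetric and defines a map $\alpha\colon F_d\to H^d_Z(\Hilb,L)$.

Next let
\[
\mathcal C=\{(I,Q)\in\cU\times\Spec B\mid Q\in I\},
\]
and let $\cA$ be the direct image of $\cO_{\mathcal C}$ on $\cU$. Over $\cU_\lambda$, the condition $Q\in I$ expresses the $Q_{i,r}$ with $z^it^r\in\lambda$ as affine functions of the other coefficients. Therefore
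\begin{equation}\label{local}
\cA|_{\cU_\lambda}=\cO_{\cU_\lambda}[\,Q_{i,r}\mid z^it^r\notin\lambda\,].
\end{equation}
The map $\alpha$ and the surjection $\cO_\cU\otimes B\to\cA$ give $\tilde\alpha\colon B\otimes F_d\to\bH(\cA)$. On $\mathcal C$ the wedge product factors through the $d$-th tensor power of $B[t,z]/(Q)$ over $B$. Hence $\tilde\alpha$ factors through a map $\alpha_R\colon R_d\to\bH(\cA)$.

\begin{lemma}\label{alpha}
The map $\alpha_R$ is injective, and $\alpha$ is bijective.
\end{lemma}
\begin{proof}
Let $\mathbb K$ be an algebraic closure of the fraction field of $B$. Since $R_d$ is free over $B$, it suffices to show that $\alpha_R\otimes_B\mathbb K$ is injective. By flat base change, its target is $H^d_Z(\mathcal C_{\mathbb K},L)$. Here $\mathcal C_{\mathbb K}$ is open in the Hilbert scheme of the plane curve $Q=0$ over $\mathbb K$, and it contains all subschemes supported on $t=0$.

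The roots of $Q(z,0)$ are distinct, so $\mathbb K[[t]][z]/(Q)\simeq\mathbb K[[t]]^n$. Those subschemes therefore form a finite set, indexed by the tuples $(d_1,\dots,d_n)$ of nonnegative integers with sum $d$. The completion of $\mathcal C_{\mathbb K}$ at such a point is that of $\prod_i\Spec(\mathbb K\otimes\Sigma_{d_i})$ at the origin, and $L$ corresponds to $\bigotimes_i\bigwedge^{d_i}\mathbb K[t]$. Local cohomology depends only on the completion. So $\alpha_R\otimes\mathbb K$ is a direct sum of tensor products of the maps
\[
\Sym^e\big(\mathbb K[t^{\pm1}]/\mathbb K[t]\big)\longrightarrow H^e_0\big(\textstyle\bigwedge^e\mathbb K[t]\big)
\]
defined in the same way as $\alpha$. These are surjective because $H^e_0$ is right exact. The module $\bigwedge^e\mathbb K[t]$ is free over $\mathbb K\otimes\Sigma_e$ on $1\wedge t\wedge\dots\wedge t^{e-1}$, so both sides have character $q^e/(q;q)_e$. Hence these maps are bijective, and $\alpha_R$ is injective.

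The map $F_d\to R_d$ is injective in weights at most $n$, and its composite with $\alpha_R$ factors through $\alpha$. As $\alpha$ does not depend on $n$, it is injective. For $n\geq d$ we have $\cU=\Hilb$. Lemma \ref{cells} and the principal specialization of Schur functions then give
\[
\ch H^d_Z(\Hilb,L)=q^d\sum_{|\lambda|=d}s_\lambda(1,q,q^2,\dots)^2 .
\]
By the Cauchy identity \cite[Ch.~I]{Ma}, this equals $\ch\Sym^dH$. So $\alpha$ is bijective.
\end{proof}

\begin{proof}[Proof of Theorem \ref{susy}]
The inclusion $AB^p\subset\Lambda$ is clear. Let $\delta\colon\cA\to\Omega=\Omega_{\cA/\cO_\cU}$ be the relative differential, which is $\cO_\cU$-linear, and let $\cA'$ be its kernel. By \eqref{local}, $\delta$ is locally obtained by base change from the differential of a polynomial ring over $\Bbbk$. Thus its kernel, image and cokernel are locally free, and
\[
\cA'|_{\cU_\lambda}=\cO_{\cU_\lambda}[\,Q_{i,r}^p\mid z^it^r\notin\lambda\,].
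\]
In particular $\cO_\cU\otimes B^p\to\cA'$ is surjective. Lemmas \ref{cells} and \ref{alpha} now give
\begin{equation}\label{kernel}
\ker\bH(\delta)=\bH(\cA')=\tilde\alpha(B^p\otimes F_d).
\end{equation}

Define $\tilde\alpha^1\colon\Omega_B\otimes F_d\to\bH(\Omega)$ in the same way as $\tilde\alpha$. It is $B$-linear and satisfies $\tilde\alpha^1d_B=\bH(\delta)\tilde\alpha$. Since $\tilde\alpha$ kills $J_d$, the map $\tilde\alpha^1$ kills both $J_d\,\Omega_B$ and $B\,d_BJ_d$. By \eqref{lift}, every $f\in\Lambda_d$ therefore has $\bH(\delta)\alpha_R(f)=0$. By \eqref{kernel} and the injectivity of $\alpha_R$, we get $f\in AB^p$.

This also shows $\Lambda_d\simeq\bH(\cA')$. Similarly $A_d\simeq\bH(\cO_\cU)$, because $\cA/\cO_\cU$ is locally free. Both characters now follow from Lemma \ref{cells}(2).
\end{proof}

\section{Semi-classical limit}\label{sec:classical}

Fix $\nu\geq0$ and let $\cS=\gr U_\nu$ for the PBW filtration. It is the tensor product of a polynomial algebra and an exterior algebra, on the coefficients of the supermatrix
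\[
X(t)=\Big((-1)^{\bar\imath}\sum_{r\geq0}e_{ij}[\nu-1-r]\,t^r\Big)=\begin{pmatrix}X_+&\beta\\ \gamma&X_-\end{pmatrix}.
\]
Let $O$ be the polynomial ring in the coefficients of $X_\pm$. For $f\in\cS$, let $\bar f\in O$ be obtained by setting $\beta=\gamma=0$. We map $R$ to $O$ by
\[
P=\det(z+X_+),\qquad Q=\det(z+X_-).
\]
Companion matrices show that this map is injective.

The next lemma is known in characteristic zero \cite{EF}, and for simple Lie algebras under restrictions on $p$ \cite{ATV}. We give a proof that works for all $p$.

\begin{lemma}\label{even}
The ring $O$ is free over $R$. Moreover $O^{JG}=R$ and $O^{\s_{\bar0}[t]}=O^pR\simeq O^p\otimes_{R^p}R$.
\end{lemma}
\begin{proof}
We work modulo $t^M$ with $M$ arbitrary. Give the coefficients of the $(i,j)$ entry of $X_+$ the auxiliary degree $-(i+j)^2$. By convexity, the top degree part of the sum of the principal $k$-minors is $\pm\prod_{i+j=k+1}(X_+)_{ij}$. These products involve disjoint sets of variables for different $k$. The vanishing of one of them modulo $t^M$ defines a union of linear subspaces of codimension $M$. The same applies to $X_-$. Hence the top degree parts of the $P_{i,r},Q_{i,r}$ form a regular sequence, and so do these elements themselves. Letting $M$ grow, we see that $O$ is flat over $R$. It is free because both rings are positively graded.

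Let $\mathcal V$ be the open set where $X_+(0)$ and $X_-(0)$ are cyclic. Its complement has codimension at least $2$. On $\mathcal V$, the matrices $X_\pm$ are conjugate to companion matrices, which gives $O^{JG}=R$. The map $\mathcal V\to\Spec R$ is smooth, and its vertical tangent vectors are the $[y,X]$ with $y\in\g_{\bar0}[t]$.

Where $X_+(0)$ has distinct eigenvalues, $X_+$ commutes with an idempotent of trace $1$, so $y$ can be chosen in $\s_{\bar0}[t]$. Thus $O^{\s_{\bar0}[t]}$ consists of the functions killed by all vertical vector fields. For $p=0$ these form $R$.

For $p>0$, complete the $P_{i,r},Q_{i,r}$ to local \'etale coordinates on $\mathcal V$. Such a function is then uniquely of the form $\sum g_y^p\,y$, where $y$ runs over the monomials in the $P_{i,r},Q_{i,r}$ with exponents less than $p$. By uniqueness the $g_y$ glue over $\mathcal V$, and then they extend to elements of $O$.
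\end{proof}

\begin{proposition}\label{classical}
The map $f\mapsto\bar f$ embeds $\cS^{\s[t]}$ into $O^p\Lambda\simeq O^p\otimes_{R^p}\Lambda$. If $\bar f$ is also $JG$-invariant, then $\bar f\in\Lambda$.
\end{proposition}
\begin{proof}
Up to sign, the odd part of $\s[t]$ acts by the derivations
\[
D_\eta\colon\ X_+\mapsto\eta\gamma,\quad X_-\mapsto\gamma\eta,\quad\beta\mapsto\eta X_--X_+\eta,\quad\gamma\mapsto0,
\]
where $\eta$ is an $m\times n$ matrix over $\Bbbk[t]$, and by their analogues with the two blocks exchanged. The operator $\eta\mapsto X_+\eta-\eta X_-$ is invertible over $O[\rho^{-1}][[t]]$.

Let $f\neq0$ be invariant, and let $f_j$ be its component of lowest degree $j$ in the odd variables. The degree $j-1$ part of the invariance equations shows that all odd partial derivatives of $f_j$ vanish. Hence $j=0$, which proves injectivity.

By Lemma \ref{even}, $\bar f$ lies in $\widetilde R=O^pR$. So $d\bar f=\sum f^{i,r}\theta_{i,r}$ is a finite sum with $f^{i,r}\in\widetilde R[\rho^{-1}]$. We claim that $f^{i,r}\in O$. For $g=\sum g_{i,r}z^it^r$ of degree less than $m+n$ in $z$, put $\varphi(g)=\sum f^{i,r}g_{i,r}$. Every vector field $v$ satisfies $v(\bar f)=\varphi(\theta(v))$.

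Let $f_{1,1}(\beta,\gamma)$ be the component of $f$ that is bilinear in $\beta$ and $\gamma$. The part of $D_\eta f=0$ that is linear in $\gamma$ and free of $\beta$ reads
\[
v(\bar f)=\pm f_{1,1}(X_+\eta-\eta X_-,\gamma),\qquad v\colon X_+\mapsto\eta\gamma,\ X_-\mapsto\gamma\eta .
\]
This identity is bilinear in $\eta,\gamma$, so it holds for all matrices $\eta,\gamma$ over $O[\rho^{-1}][[t]]$. Now let $\beta,\gamma$ denote arbitrary matrices over $\Bbbk[t]$, and determine $\eta$ by $X_+\eta-\eta X_-=\beta$. Then $v(\bar f)\in O$, and
\begin{align*}
\theta(v)&=PQ\,\tr\big(\gamma\,[(z+X_+)^{-1}\eta-\eta(z+X_-)^{-1}]\big)\\
&=-\tr\big(\gamma\,\adj(z+X_+)\,\beta\,\adj(z+X_-)\big).
\end{align*}
Thus $\varphi(t^rg)\in O$ for all $r$ whenever $g$ is the product of an entry of $\adj(z+X_+)$ and an entry of $\adj(z+X_-)$. The vector field $X_+\mapsto t^re_{11}$, $X_-\mapsto0$ gives the same conclusion for $g=Q\adj(z+X_+)_{11}$, which is monic of degree $m+n-1$.

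Near a point of $\mathcal V$, the matrices $X_\pm$ are conjugate to companion matrices. There the entries of the two adjugates span all polynomials in $z$ of degree less than $m$ and $n$ respectively. So the polynomials $g$ just listed span everything of degree less than $m+n$. Hence $f^{i,r}$ is regular on $\mathcal V$, and the claim follows.

The $f^{i,r}$ are $\s_{\bar0}[t]$-invariant, so they belong to $\widetilde R$. Therefore $\bar f$ lies in the kernel of $1\otimes d\colon O^p\otimes_{R^p}R\to O^p\otimes_{R^p}\Omega_{R/A}$. By flatness, this kernel is $O^p\otimes_{R^p}\Lambda$. If $\bar f\in O^{JG}=R$, then $f^{i,r}\in O\cap R[\rho^{-1}]=R$, so $\bar f\in\Lambda$ by \eqref{criterion}.
\end{proof}

\section{Feigin--Frenkel center of affine $\gl_{m|n}$}\label{sec:center}

Let $\mathcal Z\subset\widetilde U$ be the central subalgebra generated by the $p$-center of $U$ and the Fourier coefficients of all $Y(S_l,w)$. The passage to the completed algebra below follows the method of \cite[\S4.3]{F}.

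\begin{theorem}\label{center}\leavevmode
\begin{enumerate}
\item For every $\nu\geq0$, the image of $\mathcal Z$ in $U_\nu$ equals $U_\nu^{\g[t]}=U_\nu^{\s[t]}$, and its associated graded is $O^p\otimes_{R^p}\Lambda$. In particular, the center of $\widetilde U$ is the closure of $\mathcal Z$, and $\cent$ is generated by $\cent_p$ and the $\pd^{(r)}S_l$.
\item The algebra $\cent_{\HC}$ is generated by the $\pd^{(r)}S_l$ and the coefficients of $\det(z+\Xi_-(t))$. We have $\gr\cent_{\HC}\simeq\Lambda$.
\item Multiplication is an isomorphism $\cent_p\otimes_{\cent_p^{JG}}\cent_{\HC}\simeq\cent$.
\end{enumerate}
\end{theorem}
\begin{proof}
(1) For $r<\nu$, the symbol of $\xi(e_{ij}[r])$ in $U_\nu$ is $e_{ij}[r]^p$. The vector $S_l$ has PBW degree $l$. Its top part is obtained from $\Ber T$ by dropping $\pd$ and letting the entries supercommute. The field $e_{ij}(w)$ has symbol $(-1)^{\bar\imath}w^{-\nu}X_{ij}(w)$. Hence the coefficients of $Y(S_l,w)$ have degree at most $l$ in $U_\nu$. Modulo odd variables, their degree $l$ symbols form the series
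\[
w^{-\nu l}\cdot\big(\text{coefficient of }z^{m-n-l}\text{ in }P(z,w)/Q(z,w)\big).
\]
Symbols of central elements multiply. So every homogeneous element of $O^pA$ is the reduction of the symbol of an element of the image of $\mathcal Z$.

Let $v\in U_\nu^{\s[t]}$ have symbol $f$. By Proposition \ref{classical} and Theorem \ref{susy}, $\bar f\in O^p\Lambda=O^pA$. Choose $y$ in the image of $\mathcal Z$, of the same degree, whose symbol has reduction $\bar f$. By the injectivity in Proposition \ref{classical}, this symbol is $f$. So $v-y$ has lower degree, and induction shows that $v$ is in the image of $\mathcal Z$.

A central element of $\widetilde U$ maps into $U_\nu^{\g[t]}$ for every $\nu$, so it lies in the closure of $\mathcal Z$. For $\nu=0$, the image of $Y(S_l,w)$ is $\sum_r w^r\pd^{(r)}S_l$.

(2) If $v\in\cent_{\HC}$, then $\bar f\in\Lambda=AB^p$. The coefficients of $\det(z+\Xi_-(t))$ lie in $\cent_{\HC}$ by Lemma \ref{pcenter}, and their symbols are the $Q_{i,r}^p$. The same induction applies.

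(3) We have $\gr\cent_p=O^p$. Lemmas \ref{pcenter} and \ref{even} give $\gr\cent_p^{JG}=R^p$, so $\cent_p$ is free over $\cent_p^{JG}$. By (1) and (2), multiplication is surjective and both sides have character $\ch O^p\cdot\ch\Lambda/\ch R^p$.
\end{proof}

\begin{corollary}\label{integral}
The center of $V_\Z$ is generated as a ring by the $\pd^{(r)}S_l$. For $p>0$, its reduction spans a proper subalgebra of $\cent_{\HC}$.
\end{corollary}
\begin{proof}
Let $\cent'_k$ be the weight $k$ part of the ring generated by these elements. Let $a_k$ be the dimension of the weight $k$ part of $A$, which does not depend on $p$. By Theorem \ref{center} over $\C$, the lattice $\cent'_k$ has rank $a_k$, and its saturation in $V_\Z$ is the weight $k$ part of the center. For every $p>0$, the image of $\cent_k'$ in $V$ spans a space of dimension at least $a_k$, as one sees by taking symbols. Hence $\cent_k'$ is saturated. The last statement holds because $\ch A\neq\ch\Lambda$ for $p>0$.
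\end{proof}

\begin{remark}\upshape
For $p=0$ one may replace $S_l$ by the supertrace vectors $s_{l,l}$ of \cite{MR}. Their symbols reduce to the power sums $\tr X_+^l-\tr X_-^l$, whose coefficients also generate $A$. This is the form in which the Molev--Ragoucy conjecture is stated in \cite{AN}.
\end{remark}

\section{Duality with gauge invariants}\label{sec:dual}

\subsection{Gauge invariants}
Let $\mathcal Y$ be the space of quadruples $(W,a,b,c)$ with coefficients in $\Bbbk[[t]]$. Here $W=\pd^{m-n}+\sum_{l=1}^{m-n}w_l\pd^{m-n-l}$ with $\pd=d/dt$, while $a$ is an $n\times n$ matrix, $b$ a column and $c$ a row. The group $GL_n(\Bbbk[[t]])$ acts by
\[
(W,a,b,c)\mapsto(W,\ gag^{-1}-g'g^{-1},\ gb,\ cg^{-1}).
\]
Let $\K=\K_{m|n}$ be the ring of invariant polynomial functions. It contains the coefficients of
\[
\mathbf L=W+c(\pd+a)^{-1}b\qquad\text{and}\qquad\det(z+\psi),
\]
where $\psi=(\pd+a)^p-\pd^p$ is the $p$-curvature.

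We give the coefficients of $a,b,c,w_l$ the \emph{degrees} $1,0,m-n+1,l$. The \emph{weight} of a coefficient of $t^r$ is its degree plus $r$. Then $\K$ is graded by weight and filtered by degree. The operators $\pd^{(r)}$ act on functions on $\mathcal Y$ through translation of $t$.

\begin{theorem}\label{duality}
There is an isomorphism of commutative vertex algebras $\cent_{\HC}\simeq\K_{m|n}$ such that
\[
\sum_{l,r\geq0}t^r(\pd^{(r)}S_l)\,\pd^{m-n-l}\mapsto\mathbf L,\qquad\det(z+\Xi_-(t))\mapsto\det(z+\psi).
\]
\end{theorem}
\begin{proof}
\emph{Step 1: the Harish-Chandra image.} Let $\pi$ be the polynomial ring in the coefficients of
\[
u_i=\sum_re_{ii}[-1-r]t^r\quad(i\leq m),\qquad v_j=-\sum_re_{m+j,m+j}[-1-r]t^r\quad(j\leq n).
\]
Consider the invariants of the constant diagonal torus in $U(t^{-1}\g[t^{-1}])$. Reduction modulo the left ideal generated by the $e_{ij}[r]$ with $i<j$ defines a homomorphism $\HC$ from these invariants to $\pi$, commuting with the $\pd^{(r)}$. On symbols it is restriction to diagonal matrices, which is injective on $R$. So $\HC$ is injective on $\cent_{\HC}$.

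In Theorem \ref{MR} we have $\HC(d_i)=T_{ii}$. Put
\[
\mathbf P=(\pd+u_1)\cdots(\pd+u_m),\qquad\mathbf Q=(\pd+v_n)\cdots(\pd+v_1).
\]
Substituting $\epsilon^{-1}+\pd$ for $\pd$ in $\mathbf P\mathbf Q^{-1}$ gives $\epsilon^{n-m}\HC(\Ber T)$. Comparing the terms free of $\pd$, we obtain the formula (cf.\ \cite{AFN,MNR})
\begin{equation}\label{HC1}
\sum_{l,r}t^r\,\HC(\pd^{(r)}S_l)\,\pd^{m-n-l}=\mathbf P\mathbf Q^{-1}.
\end{equation}
The entries of $\Xi_-$ are central, and $\HC$ sends its $j$-th diagonal entry to $v_j^p-\pd^{(p-1)}v_j$. Since $(p-1)!=-1$,
\begin{equation}\label{HC2}
\HC\det(z+\Xi_-)=\prod_j\big(z+v_j^p+\pd^{p-1}v_j\big).
\end{equation}

\emph{Step 2: an embedding of $\K$.} Divide $\mathbf P=W\mathbf Q+\mathbf N$, and write $\mathbf Q=\pd^n+\sum_{i<n}\mathbf Q_i\pd^i$ and $\mathbf N=\sum_{i<n}\mathbf N_i\pd^i$. Let $a$ have entries $-1$ just above the diagonal, last row $(\mathbf Q_0,\dots,\mathbf Q_{n-1})$, and zeros elsewhere. Let $b$ be the last basis vector and $c=(\mathbf N_0,\dots,\mathbf N_{n-1})$. Evaluation at this point of $\mathcal Y$ defines a homomorphism $\sigma\colon\K\to\pi$.

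We have $(\pd+a)(1,\pd,\dots,\pd^{n-1})^{\mathsf t}=b\,\mathbf Q$, so $\sigma(\mathbf L)=\mathbf P\mathbf Q^{-1}$. The factorization of $\mathbf Q$ makes $\pd+a$ gauge equivalent to a triangular connection with diagonal entries $\pd+v_j$. As $(\pd+v)^p=\pd^p+v^p+\pd^{p-1}v$, the image of $\det(z+\psi)$ is the right side of \eqref{HC2}. By Theorem \ref{center}(2), $\HC(\cent_{\HC})\subset\sigma(\K)$.

The top degree part $f_0$ of a nonzero $f\in\K$ is invariant under the linear action obtained by dropping $g'g^{-1}$. Under that action, the points with $a$ a companion matrix and $b$ the last basis vector sweep out a dense set. Hence $f_0$ is the pullback of a unique nonzero $\phi\in R$ under
\[
Q=\det(z+a),\qquad P/Q=W(z)+c(z+a)^{-1}b .
\]
Since $f$ is invariant under the constant diagonal torus, we may compute its degree after adding $i-j$, $i-n$, $n-j$ to the degrees of $a_{ij}$, $b_i$, $c_j$. These new degrees match the entries of the point defining $\sigma$. It follows that $\sigma$ preserves weights, and that the top degree part of $\sigma(f)$ is $\phi$ evaluated at $P=\prod(z+u_i)$, $Q=\prod(z+v_j)$. Thus $\sigma$ is injective and $\gr\K\subset R$.

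It remains to show that $\ch\K\leq\ch\Lambda$ coefficientwise. Then $\sigma^{-1}\circ\HC$ is an isomorphism with the stated values on generators. Those values show that $\K$ is stable under the $\pd^{(r)}$ and that the isomorphism commutes with them.

\emph{Step 3: the case $m=n=1$.} Using the gauge transformations $1+st^r$ with $p\nmid r$ successively, we can remove all terms of $a$ except those in $t^{pj-1}$, $j\geq1$. So restriction to such $a$ is injective on $\K$. The restricted functions are invariant under constants and under $1+st^p$, all of which fix $a$. In particular they are sums of functions having equal degrees $d$ in $b$ and $c$.

A polynomial of degree $d$ in $b$ is a linear form on $\Sigma_d$, evaluated on $b(t_1)\cdots b(t_d)$, and likewise for $c$. The element $1+st^p$ multiplies this product by $\prod_i(1+st_i^p)$, whose coefficients generate $\Sigma_d^p$. So the invariants of bidegree $(d,d)$ are linear forms on $\Sigma_d\otimes_{\Sigma_d^p}\Sigma_d$. Including the remaining coefficients of $a$, we get
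\[
\ch\K_{1|1}\leq\frac1{(q^p;q^p)_\infty}\sum_{d\geq0}\frac{q^d(q^p;q^p)_d}{(q;q)_d^2}.
\]
The right side is \eqref{character} for $m=n=1$, so the theorem holds in this case. In particular, after setting $b=1$, the algebra $\gr\K_{1|1}$ is generated by the coefficients of the $ca^k$ and of $a^p$.

\emph{Step 4: the general case.} We show that $\phi\in\Lambda$ in Step 2. Restrict $f$ to $a=\mathrm{diag}(a_1,\dots,a_n)$. The result is invariant under diagonal gauge transformations, so it lies in $\Bbbk[w]\otimes\K_{1|1}^{\otimes n}$, where $\Bbbk[w]$ is generated by the coefficients of the $w_l$. Set all $b_i=1$. By Step 3, the pullback of $\phi$ under
\[
Q=\prod_i(z+a_i),\qquad P/Q=W(z)+\sum_i\frac{c_i}{z+a_i}
\]
is a polynomial in the coefficients of $w_l$, $c_ia_i^k$ and $a_i^p$. Its differential is thus a combination of the coefficients of $dw_l$, $dc_i$ and $c_i\,da_i$.

Where the $a_i(0)$ are distinct, Hermite interpolation expresses $dc_i$ and $c_i\,da_i$ as combinations of the series $d(\sum_ic_ia_i^k)$ with $0\leq k<2n$. The coefficients of these series, and of the $dw_l$, lie in $dA$. This locus is a finite \'etale cover of $\Spec R[\Delta^{-1}]$, where $\Delta$ is the discriminant of $Q(z,0)$. So the coefficients $\phi^{i,r}$ in \eqref{criterion} belong to $R[\Delta^{-1}]\cap R[\rho^{-1}]$. This intersection is $R$, because $\rho$ is irreducible and does not divide $\Delta$. Hence $\gr\K\subset\Lambda$.
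\end{proof}

\subsection{The case of $\sll_{m|n}$}
We regard $V^{\kk_c}(\s)$ as a subalgebra of $V$, and define its Harish-Chandra center as the $JG$-invariants in its center. The additive group $\Bbbk[[t]]$ acts on $\mathcal Y$ by the shifts $a\mapsto a+\mu$, $W(\pd)\mapsto W(\pd+\mu)$. They commute with gauge transformations.

\begin{corollary}\label{sl}
For all $m,n,p$ we have $\cent(V^{\kk_c}(\s))=V^{\kk_c}(\s)\cap\cent$. The Harish-Chandra center of $V^{\kk_c}(\s)$ is isomorphic to the ring of shift invariants in $\K_{m|n}$. If $m-n\neq0$ in $\Bbbk$, this is the ring of gauge invariants on the locus $w_1=0$.
\end{corollary}
\begin{proof}
The first claim follows from $V^{\s[t]}=V^{\g[t]}$ in Theorem \ref{center}(1). Let $\mu=\sum\mu_rt^r$ act on $V$ by $x[-1-r]\mapsto x[-1-r]+\mu_r\str x$. This action commutes with $\g[t]$ and $JG$. By the PBW theorem, its fixed subalgebra is $V^{\kk_c}(\s)$.

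Under $\HC$ it adds $\mu$ to every $u_i$ and $v_j$. It therefore replaces $\pd$ by $\pd+\mu$ in \eqref{HC1}, and $z$ by $z+\mu^p+\pd^{p-1}\mu$ in \eqref{HC2}. The shift on $\mathcal Y$ has the same effect on $\mathbf L$ and $\det(z+\psi)$. So the isomorphism of Theorem \ref{duality} is equivariant. The last claim holds because the shift adds $(m-n)\mu$ to $w_1$.
\end{proof}

\subsection{Large level limit and the $\W$-superalgebra}
For $p=0$ there is a unique gauge transformation with $g(0)=1$ that makes $a=0$. Hence
\[
\K_{m|n}\simeq\Bbbk[\pd^rw_l\mid l\leq m-n,\ r\geq0]\otimes\Bbbk[\pd^rb_i,\pd^rc_i\mid i\leq n,\ r\geq0]^{GL_n}.
\]
For $n=1$ the second factor is the algebra $M_0=K^\infty(\sll_2)$ of \cite{A,AN}, so $\K_{2|1}=K^\infty(\gl_2)$. For general $m>n$, this is the orbifold describing the large level limit of the hook-type coset in the conjecture of \cite{AN}; cf.\ \cite{CL}.

At the critical level, the generators of $\W^{\kk_c}(\sll_{2|1})$ in \cite[\S4.1]{AN} have integral $\lambda$-brackets. We use these brackets to define it over $\Bbbk$. As over $\C$, we obtain $\W^{\kk_c}(\gl_{2|1})$ by adjoining one central free generator.

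\begin{corollary}\label{W}
In every characteristic, there are isomorphisms of commutative vertex algebras
\begin{align*}
\cent_{\HC}(V^{\kk_c}(\gl_{2|1}))&\simeq\cent(\W^{\kk_c}(\gl_{2|1}))\simeq\K_{2|1},\\
\cent_{\HC}(V^{\kk_c}(\sll_{2|1}))&\simeq\cent(\W^{\kk_c}(\sll_{2|1}))\simeq\K_{1|1}.
\end{align*}
\end{corollary}
\begin{proof}
By \cite[Proposition 4.1]{AN}, the brackets in question are those of $V^{\kk_c}(\gl_{1|1})$. For $\gl_{1|1}$ the matrices $\Xi_\pm$ have size one, so $\cent_p\subset\cent_{\HC}$, and the whole center is $\K_{1|1}$. Since $\K_{2|1}=\Bbbk[w]\otimes\K_{1|1}$, the statement follows from Theorem \ref{duality} and Corollary \ref{sl}.
\end{proof}

\end{document}
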